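\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=green]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}

\title{Forbidden minors which force Feynman periods\\ to be multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the graph obtained from the cube by one $Y$--$\Delta$ exchange. We prove that if a graph has no $K_5$, Wagner graph, cube, octahedron or $H$ minor, then its Feynman periods are multiple zeta values, for all integer indices, in every even dimension and to all orders in the regulators. This was known for graphs of vertex width three. The new class has unbounded width and contains graphs on which parametric integration fails. Next we prove Kontsevich's point counting conjecture for all graphs with no $K_5$ or $H$ minor. Finally we show that $H$ marks the boundary. If only the other four minors are excluded, then the point counts of graph hypersurfaces span those of hyperelliptic curves of every genus.
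\end{abstract}

\tableofcontents

\section{Introduction}

Brown \cite{Brbig} observed that the complexity of a Feynman integral is governed by the minors of its graph. In view of the Robertson--Seymour theorem \cite{RSXX}, one would like to know which minors must be excluded in order that the integral evaluate to multiple zeta values. The standard sufficient condition is a bound on the width. A graph has \emph{width} at most $3$ if its edges can be ordered so that every initial segment shares at most three vertices with the remaining edges. Such graphs give multiple zeta values \cite{Brbig, Pthesis}, and their hypersurfaces have polynomially many points over finite fields \cite{BrS}. Both statements come from eliminating the edge variables one at a time, and the second fails at width $4$ \cite{BrS}.

Black, Crump, DeVos and Yeats \cite{BCDY} showed that a simple 3-connected graph has width at most $3$ exactly when it has no minor in
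\[
\cF_0=\{K_{3,3},K_5,C,H,O\}.
\]
They also showed that these are exactly the 3-connected graphs for which every edge order avoids, by splitting, the first obstruction to parametric integration. Here $C$ is the cube and $O$ is the octahedron. The graph $H$ consists of a triangle $bcd$, a vertex $a$, and three more vertices whose neighbourhoods are $\{a,b,c\}$, $\{a,b,d\}$ and $\{a,c,d\}$.

An obstruction to an algorithm need not be an obstruction to the answer. In this paper we ask which members of $\cF_0$ affect the arithmetic. We find that $K_{3,3}$ does not and that $H$ does. Let $V_8$ be the Wagner graph, an 8-cycle together with its four diameters, and put
\[
\cF_1=\{V_8,K_5,C,H,O\}.
\]

\begin{definition}
A \emph{piece} is a graph with three distinct distinguished vertices, called \emph{terminals}. Its other vertices are \emph{interior}. The \emph{constructible} pieces are generated from the pieces with no interior vertex and at most one edge (not a loop) by two operations.
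\begin{itemize}
\item \emph{Parallel composition}: identify the terminals of two pieces.
\item \emph{Appending an edge}: join a new vertex to a terminal, and make the new vertex a terminal in place of the old one.
\end{itemize}
A graph is \emph{constructible} if it underlies a constructible piece.
\end{definition}

Our starting point is a structure theorem, proved in Section \ref{sec structure}.

\begin{theorem}\label{structure}
A simple 3-connected graph is constructible if and only if it has no minor in $\cF_1$. If it has no $K_5$ or $H$ minor, then it is constructible or it is one of $V_8$, $C$, $O$.
\end{theorem}

Constructible graphs are closely related to Colin de Verdi\`ere's \emph{largeur d'arborescence} \cite{CdV}, and van der Holst \cite{vdH} found the forbidden minors for that parameter to be at most $3$. Theorem \ref{structure} should be seen as a version of his work. We include a short proof of the form we need.

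Now let $G$ be a connected graph with $h$ independent cycles, and let $\Psi_G=\sum_T\prod_{e\notin T}\alpha_e$, the sum being over spanning trees. For indices $a_e$ and a dimension $D$ with $\sum_e a_e=hD/2$, put
\begin{equation}\label{integral}
I_G=\int_{\alpha_e>0}\frac{\prod_e\alpha_e^{a_e-1}\,d\alpha_e}{\Psi_G^{D/2}}\;\delta\Big(\sum_e\alpha_e-1\Big).
\end{equation}
By the \emph{periods} of $G$ we mean all Taylor coefficients of $I_G$ at points of convergence where $D/2$ and the $a_e$ are integers. The usual Feynman period is the constant term at $a_e=1$, $D=4$. The Laurent coefficients at divergent integer points are rational linear combinations of periods \cite{Pdiv}, so all $\varepsilon$-expansions are covered. Let $\cZ$ be the $\QQ$-algebra of multiple zeta values.

\begin{theorem}\label{periods}
If $G$ has no minor in $\cF_1$, then every period of $G$ lies in $\cZ$.
\end{theorem}

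Since $V_8$ has a $K_{3,3}$ minor, this contains the theorem of Brown and Panzer for width $3$. The new class is much larger. It contains the Cartesian product of any tree with a triangle, so its width is unbounded. It also contains every $K_{3,n}$, although Brown's reduction fails for $K_{3,4}$ \cite{Brtwo}.

The closest earlier work beyond width $3$ is the method of graphical functions, due to Schnetz \cite{Sgf} and extended to even dimensions by Borinsky and Schnetz \cite{BoS}. We take from it the word ``constructible'' and the description of three-point functions on the complex plane. That method appends an edge by inverting the Laplace operator, which requires special indices. We append an edge of arbitrary index in arbitrary dimension, by an integral over the upper half plane. This is what gives all Taylor coefficients. The proof is in Section \ref{sec periods}.

For the arithmetic counterpart, let $Y_G(q)$ be the number of points of $\FF_q^{E(G)}$ at which $\Psi_G\ne0$. Kontsevich conjectured that $Y_G$ is a polynomial in $q$. This is true for graphs with at most twelve edges \cite{Stem}, but Belkale and Brosnan \cite{BB} disproved it and asked for the largest classes of graphs on which it holds. Explicit counterexamples are given in \cite{Doryn, SFq, BrS}.

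\begin{theorem}\label{counts}
If $G$ has no $K_5$ or $H$ minor, then $Y_G(q)$ is a polynomial in $q$.
\end{theorem}

The graphs with no minor in $\cF_1\setminus\{H\}$ are those of branch width at most $3$ \cite{BT}. They behave very differently.

\begin{theorem}\label{wild}
\begin{enumerate}
\item There is a planar graph $G$ with no $C$ or $O$ minor for which $Y_G(q)$ is not a polynomial.
\item Let $X$ be the affine curve $y^2=c\prod_i(x-a_i)$, where $c\in\QQ^\times$ and $a_i\in\QQ$. There are graphs $G_j$ of branch width at most $3$, rational functions $r_j$ and an integer $N\ge1$ such that
\[
|X(\FF_q)|=\sum_j r_j(q)\,Y_{G_j}(q)\qquad\text{for all $q$ coprime to $N$.}
\]
\end{enumerate}
\end{theorem}

In particular, for $\cF\subseteq\{C,H,O\}$, Kontsevich's conjecture holds for the planar graphs with no minor in $\cF$ if and only if $H\in\cF$. Theorems \ref{counts} and \ref{wild} are proved in Sections \ref{sec counts} and \ref{sec wild}. We do not obtain the full list of forbidden minors for either property, and Theorem \ref{wild} makes no claim about periods.

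\section{3-connected graphs with no $\cF_1$ minor}\label{sec structure}

A \emph{3-tree} is a graph built from copies of $K_4$ by gluing along triangles. Let $Q$ be a 4-clique of a 3-tree $T$. We call a triangle $\tau\subset Q$ \emph{open} if it lies in another 4-clique. The neighbourhood of each component of $T-Q$ is an open triangle. The \emph{branch} at $\tau$ is the union of the components with neighbourhood $\tau$. It is nonempty exactly when $\tau$ is open.

\begin{lem}\label{twoopen}
A simple 3-connected graph $G$ with no minor in $\cF_1$ is a spanning subgraph of a 3-tree in which every 4-clique has at most two open triangles.
\end{lem}

\begin{proof}
The forbidden minors for tree width at most $3$ are $K_5$, $V_8$, $O$ and the pentagonal prism \cite{APC, ST}. The last has a cube minor, so $G$ is a spanning subgraph of a 3-tree $T$. Choose $T$ with as few 4-cliques having three or more open triangles as possible, and suppose that $Q=\{a,b,c,d\}$ is such a clique.

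By 3-connectivity, each component of $G-Q$ in the branch at $\tau$ is adjacent to all of $\tau$. Four open triangles would therefore give a cube minor. So we may assume that the open triangles are $abc$, $abd$ and $acd$. Let $B_{bc}$ be the subgraph of $G$ induced by $b$, $c$ and the branch at $abc$, and define $B_{bd}$ and $B_{cd}$ likewise.

We now argue as in \cite[Lemma 2]{BCDY}. If $B_{bc}$ contains a cycle, take three disjoint paths from $\{a,b,c\}$ to this cycle. Contracting gives the edge $bc$ together with a vertex adjacent to $a$, $b$ and $c$. If all three subgraphs contain cycles, we obtain an $H$ minor. So we may assume that $B_{bc}$ is a forest. It is connected, and every vertex of the branch has degree at least two in it. Hence it is a path $b=v_0,v_1,\ldots,v_m=c$.

Keep the branches at $abd$ and $acd$, and replace $Q$ and the branch at $abc$ by the chain of cliques $\{a,d,v_i,v_{i+1}\}$ for $0\le i<m$. The result is a 3-tree containing $G$. Each new clique has two open triangles, and the cliques we kept have the same open triangles as before. This contradicts the choice of $T$.
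\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose that $G$ has no minor in $\cF_1$. As $K_4$ is constructible, we may assume that the 3-tree $T$ of Lemma \ref{twoopen} has an open triangle. Let $\tau=\{x_1,x_2,x_3\}$ be an open triangle and let $W$ be a component of $T-\tau$. We show by induction on $|W|$ that $G[W\cup\tau]$ is a constructible piece with terminals $\tau$. Edges between terminals can be added by parallel composition, so we ignore them.

Let $y\in W$ be the vertex for which $\tau\cup\{y\}$ is a clique. This clique has at most one further open triangle, so we may assume that $W-y$ is the branch, possibly empty, at $\tau'=\{x_1,x_2,y\}$. By induction and parallel composition, $G[W\cup\tau']$ is constructible with terminals $\tau'$. The only possible neighbour of $x_3$ in $W$ is $y$, and it is a neighbour because $G$ is 3-connected. Appending $yx_3$ completes the induction. A parallel composition over the components of $T-\tau$ now gives $G$.

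For the converse, note that each $F\in\cF_1$ has at least ten edges, minimum degree at least three, and no vertex cover of size three. Moreover, in any partition of $E(F)$ into two sets with at most three common vertices, one set has at most four edges. Suppose that $F$ is a minor of a constructible graph. Take a minimal piece of the construction containing at least five edges of $F$. At most four edges of $F$ lie outside it. If the piece arises by appending an edge, then $|E(F)|\le4+1+4$, which is false. Otherwise $E(F)$ is partitioned into three sets of size at most four, and all vertices common to two of them lie in a set $X$ of size at most three. The ends of an edge avoiding $X$ would be incident with at least five edges, all in one set. So $X$ is a vertex cover, a contradiction.

For the last statement we use Seymour's splitter theorem \cite{Sey}. If a simple 3-connected graph has $F\in\{V_8,C,O\}$ as a proper minor, then it has a minor obtained from $F$ by adding an edge between nonadjacent vertices, or by splitting a vertex into two adjacent vertices of degree at least three. We check the cases.
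\begin{itemize}
\item Label $V_8$ cyclically by $0,\ldots,7$. Adding $02$ gives $K_5$ after contracting $15,34,67$. Adding $03$ gives $K_5$ after contracting $12,45,67$.
\item Adding a face diagonal to $C$ gives $H$ after contracting one edge. Adding a long diagonal gives $K_5$ after contracting alternate edges of the hexagon that avoids it.
\item Adding an edge to $O$ gives $K_5$ after contracting one edge. The planar splitting of a vertex of $O$ gives $H$ after deleting one edge, and the nonplanar splitting gives $K_5$ after contracting two edges.\qedhere
\end{itemize}
\end{proof}

\section{Periods}\label{sec periods}

We prove Theorem \ref{periods} by following the construction of the graph in position space. The shape of a triangle is a point of the upper half plane $\HH$, and appending an edge will be an integral over $\HH$. Each such integral carries a factor $1/\pi$, which we remove by a reality argument.

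\subsection{Polylogarithms}

Let $M_n$ be the space of $n$-tuples $(t_1,\ldots,t_n)$ of distinct points of $\mathbb{C}\setminus\{0,1\}$. It is the moduli space of $n+3$ points on the projective line. Consider the homotopy invariant iterated integrals of the forms $d\log t_i$, $d\log(1-t_i)$ and $d\log(t_i-t_j)$, regularized at the corner $0<t_1\ll\cdots\ll t_n\ll1$. Let $\cL_n$ be their span over $\cZ$ and the regular functions on $M_n$ defined over $\QQ$. Its elements are real on the simplex $0<t_1<\cdots<t_n<1$. Put
\[
\cP_n=\cL_n+i\pi\cL_n,\qquad\text{so that}\qquad\cP_0=\cZ+i\pi\cZ .
\]
We use the following facts from \cite{Brmod}.
\begin{itemize}
\item[(P1)] $\cP_n$ is a ring. It is stable under analytic continuation and under permutations of the $n+3$ points, and it contains the pullback of $\cP_{n-1}$ under forgetting a point.
\item[(P2)] $\cP_n$ is closed under differentiation and under taking primitives in any one variable.
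\item[(P3)] Near a boundary point of the stable compactification of $M_n$, a branch of an element of $\cP_n$ is a polynomial in the logarithms of the normal crossing coordinates. Its coefficients are meromorphic, with poles only on the boundary. If $u$ is one of $t_n-t_j$, $t_n$, $t_n-1$, $1/t_n$, then the coefficients of the expansion in $u$ and $\log u$ lie in $\cP_{n-1}$.
\end{itemize}
In particular, a convergent integral in $t_n$ from $0$ to $1$ lies in $\cP_{n-1}$.

We call a real analytic function of $z\in\HH$ \emph{polylogarithmic} if it is locally a branch of an element of $\cP_2$ evaluated at $(z,\bar z)$. For functions of distinct $z,w\in\HH$ we use $\cP_4$ and $(z,\bar z,w,\bar w)$ in the same way.

The next lemma is in the spirit of the integration theory of Banks, Panzer and Pym \cite{BPP}. We need poles of arbitrary order, so we give a proof.

\begin{lem}\label{stokes}
Let $\Phi(z,w)$ be single valued and polylogarithmic, and absolutely integrable over $w\in\HH$ for every $z$. Then $\int_{\HH}\Phi\,dw\wedge d\bar w$ is locally given by an element of $\cP_2$. If $\Phi(w)$ is an absolutely integrable polylogarithmic function of one point, then its integral lies in $\cP_0$.
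\end{lem}

\begin{proof}
We prove the first statement. The second is the same argument without the cut. Let $z$ vary in a small disc, and cut $\HH$ along the vertical ray from $z$ to $\infty$. On the resulting simply connected domain choose $P\in\cP_4$ with $\partial P/\partial\bar w=\Phi$. Then $\Phi\,dw\wedge d\bar w=-d(P\,dw)$, and we apply Stokes' theorem.

First we consider the sides. Along each of the three real intervals between $0$, $1$ and $\infty$, expand in $\bar w-w$ and its logarithm. As $\Phi$ is integrable, its expansion has no negative powers. Hence the expansion of $P$ consists of a constant term and terms with positive powers. So $P$ extends continuously to the interval, and its boundary value lies in $\cP_3$, in the variables $z,\bar z,w$. Across the cut, the jump of $P$ has zero derivative in $\bar w$, because $\Phi$ is single valued. So the jump also lies in $\cP_3$. By (P2), on each of these four sides, with the cut counted once, the form to be integrated is $dR$ for some $R\in\cP_3$.

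Next we consider the corners, which are at $z$, $0$, $1$ and, twice, at $\infty$. Let $u$ be $w-z$, $w$, $w-1$ or $1/w$ accordingly, and write $P\,dw=p\,du$. By (P3), on the sector at the corner we have
\[
p=\sum_{m\ge-M}\ \sum_{k\le K}u^m(\log u)^k\,g_{m,k}(\bar u/u).
\]
At $z$ this is the double expansion in $u$ and $\bar u$, grouped by total degree. At the other corners, $u$ and $\bar u/u$ are coordinates on the compactification. The only further boundary divisor which the closed sector meets there is $\bar u/u=1$, and we have seen that the expansion of $p$ along it has no unbounded terms. In all cases, then, the terms with $m\ge0$ sum to $O(|\log|u||^K)$, uniformly on the sector.

The term of $\partial p/\partial\bar u$ coming from $g_{m,k}$ is $u^{m-1}(\log u)^kg_{m,k}'$. Suppose that some $g_{m,k}'$ with $m\le-1$ is nonzero. Taking the least such $m$ and then the greatest $k$, we see that $\partial p/\partial\bar u$ is not integrable on a subsector, contrary to hypothesis. So the $g_{m,k}$ with $m\le-1$ do not depend on $\bar u/u$. They are then coefficients of an iterated expansion of $p$, and lie in $\cP_2$ by (P3). We conclude that
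\[
p\,du=dS+O(|\log|u||^K)\,du,
\]
where $S$ is a finite sum of terms $u^m(\log u)^k$ with coefficients in $\cP_2$.

Now remove the sets $|u|<r$ from the corners and let $r\to0$. The integral over each small arc is the difference of the values of $S$ at its ends, up to $o(1)$. So the whole integral is a signed sum, over the ends of the sides, of limits of $R-S$. At an end of the cut, $S$ here means the difference of the functions $S$ on the two banks. Each $R-S$ lies in $\cP_3$ and has derivative $O(|\log|u||^K)$. Its limit therefore exists and is the constant term of its expansion in $u$, which lies in $\cP_2$.
\end{proof}

\subsection{Three-point functions}

The integral \eqref{integral} converges exactly when $\sum_{e\in\gamma}a_e>h_\gamma D/2$ for every nonempty proper edge set $\gamma$, where $h_\gamma$ is its number of independent cycles; see for example \cite{Pthesis}. This is an open condition. If $G$ has at least two edges, it forces $G$ to be loopless and 2-connected, and it forces $0<a_e<D/2$. Put
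\[
\lambda=D/2-1,\qquad b_e=D/2-a_e .
\]
At an integer point of convergence, $\lambda$ and all $b_e$ are positive integers. We fix such a point. All Taylor coefficients below are taken there.

The substitution $c_e=1/\alpha_e$ turns \eqref{integral} into
\begin{equation}\label{kirch}
I_G=\int_{c_e>0}\frac{\prod_ec_e^{b_e-1}\,dc_e}{K_G^{D/2}}\;\delta\Big(\sum_ec_e-1\Big),\qquad K_G=\sum_T\prod_{e\in T}c_e,
\end{equation}
where $\sum_eb_e=(|V(G)|-1)D/2$.

Let $G$ be a piece with terminals $1,2,3$ and $n$ interior vertices, and regard the $c_e$ as conductances. Let $\Delta_G$ be the principal minor of the Laplacian on the interior vertices. Eliminating these vertices leaves conductances $C_{12},C_{13},C_{23}\ge0$ between the terminals. Define
\[
F_G(d_{12},d_{13},d_{23})=\int_{c_e>0}\Delta_G^{-D/2}\exp\Big(-\sum_{i<j}C_{ij}d_{ij}\Big)\prod_ec_e^{b_e-1}\,dc_e .
\]
This function is monotone, and homogeneous of degree $nD/2-\sum_eb_e$. So if it is finite at one positive triple, it is finite at all of them, and holomorphic where all $\operatorname{Re}d_{ij}>0$. For $z\in\HH$ put
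\[
f_G(z)=\frac{\Gamma(\lambda)^n}{\prod_e\Gamma(b_e)}\,F_G\big(1,\;z\bar z,\;(1-z)(1-\bar z)\big).
\]
A single edge gives $1$, $|z|^{-2b}$ or $|1-z|^{-2b}$, and parallel composition multiplies these functions. We write $d^2w$ for Lebesgue measure on $\HH$.

\begin{lem}\label{formulas}
The following hold for real $\lambda>0$ and $b_e>0$, as identities in $(0,\infty]$.
\begin{enumerate}
\item If $G'$ is obtained by appending an edge with parameter $b$ at terminal $3$, then
\[
f_{G'}(z)=\frac1\pi\int_{\HH}\frac{|w-\bar w|^{2\lambda}}{|(z-\bar z)(w-\bar w)|^{b}}\;k\!\left(\frac{(z-w)(\bar z-\bar w)}{(z-\bar z)(w-\bar w)}\right)f_G(w)\,d^2w,
\]
where $k(\tau)=\int_0^1(u(1-u))^{\lambda-1}(u-\tau)^{-b}\,du$.
\item If $G$ is connected and $\sum_eb_e=(n+2)D/2$, then
\[
I_G=\frac{\prod_e\Gamma(b_e)}{\Gamma(\lambda)^{n-1}\,\Gamma(2\lambda)\,\Gamma(\lambda+1)}\cdot\frac1\pi\int_{\HH}|w-\bar w|^{2\lambda}f_G(w)\,d^2w .
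\]
\end{enumerate}
\end{lem}

\begin{proof}
On the half space $\xi_3>0$ of $\mathbb{R}^3$ take the measure
\[
d\mu=\frac{2}{\pi\Gamma(\lambda)}\,\xi_3^{2\lambda-1}\,d\xi_1\,d\xi_2\,d\xi_3 .
\]
For $\sigma>0$ and any point $m$ of the plane $\xi_3=0$ we have $\int e^{-\sigma|\xi-m|^2}d\mu=\sigma^{-D/2}$. Suppose that a vertex at $\xi$ is joined, with total conductance $\sigma$, to vertices in this plane. Completing the square shows that integration against $\mu$ eliminates the vertex and supplies the factor $\sigma^{-D/2}$.

Identify the plane with $\mathbb{C}$, and place the terminals of $G'$ at $0$, $1$ and $z$. The new interior vertex has total conductance $\sigma=C_{13}+C_{23}+c$, and $\Delta_{G'}=\sigma\Delta_G$. Integrating over the new conductance $c$ gives
\[
F_{G'}=\Gamma(b)\int|\xi-z|^{-2b}\,F_G\big(1,|\xi|^2,|\xi-1|^2\big)\,d\mu .
\]
Write $(\xi_2,\xi_3)=y(\cos\theta,\sin\theta)$, and put $w=\xi_1+iy$ and $u=(1-\cos\theta)/2$. Then $|\xi|=|w|$ and $|\xi-1|=|w-1|$, while
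\[
d\mu=\frac{|w-\bar w|^{2\lambda}(u(1-u))^{\lambda-1}}{\pi\Gamma(\lambda)}\,du\,d^2w,\qquad
|\xi-z|^2=|z-w|^2-u(z-\bar z)(w-\bar w).
\]
This proves the first formula.

For the second, integrate terminal $3$ of $G$ against $\mu$. Put $\sigma=C_{13}+C_{23}$ and $\kappa=C_{12}+C_{13}C_{23}/\sigma$, so that $K_G=\Delta_G\sigma\kappa$. We obtain
\[
\int F_G\,d\mu=\int K_G^{-D/2}\,\kappa^{D/2}e^{-\kappa}\prod_ec_e^{b_e-1}dc_e=\Gamma(D/2)\,I_G,
\]
where the last step integrates out the overall scale of the $c_e$. On the left, the integral over $u$ is $\Gamma(\lambda)^2/\Gamma(2\lambda)$.
\end{proof}

\begin{prop}\label{polylog}
Let $G$ be constructible and suppose that $I_G$ converges at the chosen integer point. For every piece $G'$ in the construction of $G$, the Taylor coefficients of $f_{G'}$ are polylogarithmic.
\end{prop}

\begin{proof}
The integral $I_G$ converges on a neighbourhood of the point, and all integrands are positive. By Lemma \ref{formulas}, every $f_{G'}$ is finite on this neighbourhood. The underlying integrands are exponentials of affine functions of the parameters. For nearby complex parameters, they are therefore dominated by the sum of their values at the vertices of a small real simplex. By Cauchy's estimates we may take Taylor coefficients under the integral signs, and the resulting integrals converge absolutely.

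We use induction on the construction. The claim is clear for single edges and is preserved by products. A permutation of the terminals permutes $0,1,\infty$, possibly exchanges $z$ and $\bar z$, and multiplies $f$ by powers of $|z|^2$ and $|1-z|^2$. The exponents are integers at our point, so the claim is preserved by (P1). It remains to append an edge at terminal $3$.

The Taylor coefficients of $k$ are convergent integrals of elements of $\cP_2$ in the variables $\tau,u$, so they lie in $\cP_1$. The argument of $k$ in Lemma \ref{formulas} is a cross ratio of $z,\bar z,w,\bar w$. The remaining factor is rational over $\QQ$ at the integer point, because $2\lambda$ is even and $(z-\bar z)(w-\bar w)<0$. Its derivatives bring in $\log|w-\bar w|=\log(w-\bar w)-i\pi/2$ and the same function of $z$. Thus every Taylor coefficient of the integrand is single valued and polylogarithmic.

Let $g$ be a Taylor coefficient of $f_{G'}$. Since $d^2w=\frac i2\,dw\wedge d\bar w$, Lemma \ref{stokes} shows that $i\pi g$ is polylogarithmic. Now $g$ is a holomorphic function of $d_{13}=z\bar z$ and $d_{23}=(1-z)(1-\bar z)$ where these have positive real part, and it is real where they are positive. Treat $z$ and $\bar z$ as independent variables. Start at $(\frac12+iy,\frac12-iy)$ with $y$ small, and rotate $y$ to reach the simplex $0<z<\bar z<1$. There $g$ is real, while $i\pi g=A+i\pi B$ with $A,B\in\cL_2$. As $A$ and $B$ are real on the simplex, $A=0$ and $g=B$. So $g$ is polylogarithmic.
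\end{proof}

\subsection{Proof of Theorem \ref{periods}}

Call a quotient of Gamma functions \emph{balanced} if its arguments are positive integers at our point, and the sums of the arguments in the numerator and in the denominator differ by a constant. Since
\[
\log\Gamma(1+x)=-\gamma x+\sum_{k\ge2}\zeta(k)(-x)^k/k,
\]
the Taylor coefficients of a balanced quotient lie in $\cZ$.

We use induction on the number of edges. A graph with one edge has $I_G=1$, so we may assume that $G$ is 2-connected. If $G$ consists of parallel edges then $I_G=\prod_e\Gamma(b_e)/\Gamma(D/2)$, and if $G$ is a triangle then $I_G=\prod_e\Gamma(a_e)/\Gamma(D/2)$. Both are balanced.

Suppose that $G$ is simple and 3-connected. Then it is constructible by Theorem \ref{structure}. The prefactor in Lemma \ref{formulas}(2) is balanced, because $\sum_eb_e=(n+2)(\lambda+1)$. Let $g$ be a Taylor coefficient of the other factor. By Proposition \ref{polylog} and Lemma \ref{stokes}, $i\pi g\in\cZ+i\pi\cZ$. As $g$ is real, $g\in\cZ$.

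Otherwise $G$ is the union of edge disjoint subgraphs $A$ and $B$ with exactly two common vertices and at least two edges each. Let $e$ be a new edge joining these vertices. Then $A+e$ and $B+e$ are proper minors of $G$. Let $A$ have $n$ other vertices, let $\Delta_A$ be the Laplacian minor on them, and let $\kappa$ be the effective conductance of $A$. Then $K_G$ equals $\Delta_AK_{B+e}$ with $c_e=\kappa$.

Use $\kappa$ as the scale of the variables of $A$ in \eqref{kirch}. This gives $I_G=J\cdot I_{B+e}$, where $e$ has the parameter $b=\sum_{e'\in A}b_{e'}-nD/2$ and $J>0$ depends only on $A$. So $I_{B+e}$ converges, and $0<b<D/2$. The same factorization applies to $A+e$, with the parameter $D/2-b$ on $e$. It gives $I_{A+e}=J\,\Gamma(b)\Gamma(D/2-b)/\Gamma(D/2)$. Hence
\begin{equation}\label{twosum}
I_G=\frac{\Gamma(D/2)}{\Gamma(b)\,\Gamma(D/2-b)}\;I_{A+e}\,I_{B+e}.
\end{equation}
The prefactor is balanced, and the induction is complete. \qed

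\medskip

Panzer \cite{Pprop, Pdiv} proved that the periods of graphs with at most five independent cycles are rational linear combinations of alternating multiple zeta values. This applies to $V_8$ and $C$, and by \eqref{kirch} the octahedron has the same periods as its dual $C$. Theorem \ref{structure} and \eqref{twosum} therefore give the following.

\begin{corollary}
If $G$ has no $K_5$ or $H$ minor, then its periods are rational linear combinations of alternating multiple zeta values.
\end{corollary}

\section{Point counts}\label{sec counts}

Let $N_G(q)$ be the number of $c\in\FF_q^{E(G)}$ with $K_G(c)\ne0$. Each of $Y_G$ and $N_G$ is an integer linear combination of the other function on minors of $G$; see \cite{Sta} or \cite[Section 2]{BB}. So we may work with $N_G$. We again pass to position space, much as in \cite{BB, SFq}. The argument is valid in every characteristic.

\subsection{Null placements}

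Let $\mathbb{V}=\FF_q^{2m}$ carry the quadratic form $Q=\sum_{i=1}^mu_iv_i$, and put $t=q^m$. For points $x_i\in\mathbb{V}$ write $d_{ij}=Q(x_i-x_j)$, and call the pair \emph{null} if $d_{ij}=0$. We write $[\,\cdot\,]$ for the indicator of a condition.

Let $G$ be a piece with $n$ interior vertices. Define $Z_G(x_1,x_2,x_3)$ to be $t^{-n}$ times the number of maps $V(G)\to\mathbb{V}$ which send terminal $i$ to $x_i$ and make every edge null. For a function $F$ on $\mathbb{V}^3$ put $\langle F\rangle=t^{-4}\sum_{x_1,x_2,x_3}F$.

Let $\psi$ be a nontrivial additive character of $\FF_q$, and write $[d=0]=q^{-1}\sum_c\psi(cd)$ on each edge. If the reduced Laplacian with weights $c$ has corank $\rho(c)$, then each of the $m$ pairs of coordinates contributes $q^{|V(G)|+1+\rho(c)}$. Hence
\begin{equation}\label{corank}
\langle Z_G\rangle=q^{-|E(G)|}\sum_{c}t^{\rho(c)}.
\end{equation}
For fixed $q$ this is a polynomial in $t$, with constant term $q^{-|E(G)|}N_G(q)$.

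Take $x_1=0$, $x_2=e\ne0$ and $x_3=x$. To a point $y$ attach the polynomial $p_y(s)=Q(y-se)$. Its coefficient of $s^2$ is $Q(e)$, and its values at $0$ and $1$ are $Q(y-x_1)$ and $Q(y-x_2)$. Let $r(p)$ be the number of roots of $p$ in $\FF_q$, and let $r(p,p')$ be the number of common roots of $p$ and $p'$ in $\FF_q$.

\begin{lem}\label{kernel}
Let $p$ be a polynomial of degree at most two whose coefficient of $s^2$ is $Q(e)$. The number of $y$ with $p_y=p$ is
\[
M(p)=t^2q^{-2}+tq^{-1}(r(p)-1).
\]
The number of these with $Q(y-x)=0$ is
\[
M_x(p)=t^2q^{-3}\,\eta+tq^{-2}\,\nu .
\]
Here $\eta=q\,[p(s_0)=0]$ if $x=s_0e$, and $\eta=1$ if $x\notin\FF_qe$, while
\[
\nu=\begin{cases}
1-r(p_x)+q\,r(p,p_x)-q\,[p=p_x]&\text{if }Q(e)\ne0,\\
-r(p_x)+q\,r(p,p_x)+q\,[p-p_x\text{ is a nonzero constant}]&\text{if }Q(e)=0.
\end{cases}
\]
\end{lem}

\begin{proof}
Detect conditions $Q(y-x_i)=\gamma_i$, for $1\le i\le k$, by the characters $\psi(\alpha_i(Q(y-x_i)-\gamma_i))$. If $\sigma=\sum\alpha_i\ne0$, write $\alpha=\sigma\beta$, complete the square, and use $\sum_y\psi(\sigma Q(y))=t$. If $\sigma=0$, the exponent is linear in $y$. The number of solutions is therefore
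\begin{equation}\label{gauss}
q^{-k}\Big(t\,(qR-q^{k-1})+t^2\sum_{\alpha}\psi\Big(\sum_i\alpha_i(Q(x_i)-\gamma_i)\Big)\Big).
\end{equation}
The sum is over the $\alpha$ with $\sum\alpha_i=0$ and $\sum\alpha_ix_i=0$, and $R$ counts the $\beta$ with
\[
\sum_i\beta_i=1,\qquad\sum_{i<j}\beta_i\beta_jd_{ij}=\sum_i\beta_i\gamma_i .
\]
For $k=2$ and $\beta=(1-s,s)$, the last equation is $p(s)=0$. This gives $M(p)$.

For $k=3$ and $\gamma_3=0$, the sum over $\alpha$ is $\eta$. Put $g=p_x-p$, which has degree at most one. For $\beta=(\kappa(1-s),\kappa s,1-\kappa)$ with $\kappa\ne0$, the equation is $(1-\kappa)p_x(s)=p(s)$. For given $s$, the number of solutions $\kappa$ is
\[
[p_x(s)\ne0]-[g(s)=0]+q\,[p_x(s)=p(s)=0].
\]
The remaining $\beta$ have the form $(-\kappa,\kappa,1)$, and for them the equation is $Q(e)\kappa^2=(g(1)-g(0))\kappa$. Adding up gives $R=q+\nu$ in both cases.
\end{proof}

\subsection{Proof of Theorem \ref{counts}}

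To a triple $(x_1,x_2,x_3)$ attach the binary quadratic form $Q(\sum\alpha_ix_i)$ on the plane $\sum\alpha_i=0$. The \emph{type} of the triple records which points coincide, which pairs are null, whether the points are collinear, and whether this form vanishes at none, one, two or all of the points of $\mathbb{P}^1(\FF_q)$. There are finitely many types, and the definition is symmetric in the three points.

The \emph{pattern} of a polynomial $p$ records whether $0$ and $1$ are roots, and whether $p$ has no root, one root, two roots, or is zero. For $e\ne0$, the type of $(0,e,y)$ is determined by whether $e$ is null, by the pattern of $p_y$, and by whether $y$ is $0$, $e$, another point of $\FF_qe$, or none of these.

\begin{prop}\label{types}
Let $G$ be a constructible piece. On the triples of any one type, $Z_G$ is given by a single element of $\QQ[q^{\pm1},t^{\pm1}]$. Consequently $N_G(q)$ is a rational function of $q$.
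\end{prop}

\begin{proof}
The first statement holds for single edges and is preserved by products. Appending an edge at terminal $3$ replaces $Z$ by
\[
t^{-1}\sum_{y\,:\,Q(y-x)=0}Z(0,e,y).
\]
We must show that the number of $y$ in this sum for which $(0,e,y)$ has a given type is a Laurent polynomial depending only on the type of $(0,e,x)$.

Suppose that $e\ne0$. The points $y=se$ in the sum are given by the roots of $p_x$. The numbers of roots equal to $0$, equal to $1$, and equal to neither are determined by the type of $(0,e,x)$. So it suffices to sum $M_x(p)$ over all $p$ of a given pattern.

The number of such $p$ is a polynomial in $q$. So is the number of them vanishing at a given $s$, and this polynomial depends only on whether $s$ is $0$, $1$ or neither. These two facts handle $\eta$ and all terms of $\nu$ but the last. The sum of $[p=p_x]$ is determined by the pattern of $p_x$. Finally let $Q(e)=0$, and consider the $p\ne p_x$ which differ from $p_x$ by a constant. If $p_x$ is constant, they are the other constants. If not, there is exactly one for each root other than that of $p_x$. In both cases the count has the required form.

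Suppose that $e=0$. Then the type of $(0,0,y)$ only records whether $y$ is zero, null or neither. By \eqref{gauss} with $k\le2$, the required counts are Laurent polynomials which depend only on the same information about $x$.

The formula for $M(p)$ shows in the same way that the number of triples of each type is a Laurent polynomial. So $\langle Z_G\rangle\in\QQ[q^{\pm1},t^{\pm1}]$. For each $q$, compare the coefficients of $t^0$ in \eqref{corank}.
\end{proof}

A rational function which takes integer values at all prime powers is a polynomial. So it suffices to show, by induction on the number of edges, that $N_G$ is a rational function whenever $G$ has no $K_5$ or $H$ minor. For at most twelve edges this is Stembridge's theorem \cite{Stem}, which covers $V_8$, $C$ and $O$. The other simple 3-connected graphs are covered by Theorem \ref{structure} and Proposition \ref{types}. The function $N_G$ vanishes on disconnected graphs and is multiplicative over blocks.

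There remains a 2-connected graph $G=A\cup B$, with $e$ as in the proof of \eqref{twosum}. Write $A'$ and $B'$ for $A$ and $B$ with the ends of $e$ identified. Then
\[
K_G=K_AK_{B'}+K_{A'}K_B .
\]
Points where $K_A=K_{A'}=0$ do not contribute. On the others consider $K_A/K_{A'}\in\mathbb{P}^1(\FF_q)$, which is homogeneous of degree one. It takes the value $0$ at $n_0$ points, the value $\infty$ at $n_\infty$ points, and each other value at the same number $n_1$ of points. We have
\[
N_A=(q-1)n_1+n_\infty,\qquad N_{A'}=n_0+(q-1)n_1,\qquad N_{A+e}=(q-1)N_{A'}+qn_\infty .
\]
By induction $n_0$, $n_1$ and $n_\infty$ are rational functions of $q$. Hence so is
\[
N_G=n_0N_B+n_1(N_{B+e}-N_B)+n_\infty N_{B'}.
\]
This proves Theorem \ref{counts}. \qed

\section{Allowing an $H$ minor}\label{sec wild}

The \emph{cascade} of pieces with terminals $(x_1,x_2,y)$ and $(x_1,y,x_3)$ is their union, with terminals $(x_1,x_2,x_3)$. On functions it is the operation
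\[
t^{-1}\sum_yF(x_1,x_2,y)\,F'(x_1,y,x_3).
\]
Appending an edge is the case where one piece is a single edge. A graph built from single edges by parallel compositions and cascades has branch width at most $3$, because each piece meets the rest of the graph in at most three vertices. We show that cascades produce equalities between distances, and that these suffice to do arithmetic on a line.

\subsection{Equal distances}

By \eqref{corank} we only need constant terms in $t$. Fix $q$ and let $m$ vary. Let $\cN$ be the $\mathbb{C}[t]$-module spanned by the functions
\[
t^k\,[\ell_1=\cdots=\ell_k=0]\;g .
\]
Here each $\ell_j$ is an $\FF_q$-linear combination of the points with coefficient sum zero, and $g$ is any function of the $d_{ij}$.

This module is closed under products. It is also closed under $t^{-1}\sum_y$. Indeed, if some $\ell_j$ involves $y$, we eliminate $y$ and lose one equation. If not, we expand $g$ in characters and sum over $y$ as in the proof of Lemma \ref{kernel}. This gives either $t$, or $t^2$ times the indicator of one new equation.

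It follows that $\langle F\rangle$ is a polynomial in $t$ for $F\in\cN$. We write $\langle F\rangle_0$ for its constant term. Congruence modulo $t\cN$, written $\equiv$, respects products, cascades and $\langle\,\cdot\,\rangle_0$.

\begin{definition}
A function $F$ is \emph{available} if $F\equiv\sum_jr_j(q)Z_{G_j}$, where the $G_j$ are built by parallel compositions and cascades, and neither they nor the $r_j\in\QQ[q^{\pm1}]$ depend on $q$.
\end{definition}

Available functions are closed under products, cascades and permutations of the terminals. If $F$ is available, then $\langle F\rangle_0$ is a linear combination of the counts $N_{G_j}(q)$. Put
\[
\Pi=[d_{12}d_{13}d_{23}\ne0],\qquad\Lambda=t\,[x_1,x_2,x_3\text{ are collinear}],\qquad E_1=[d_{12}=d_{13}],
\]
and define $E_2$ and $E_3$ symmetrically. The function $\Pi$ is available, being a polynomial in single edges. On its support let $\epsilon\in\{-1,0,1\}$ be one less than the number of zeros in $\mathbb{P}^1(\FF_q)$ of the binary form of the triple. Thus $\epsilon=r(p_x)-1$, and $\epsilon=0$ on collinear triples.

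\begin{lem}\label{isosceles}
The functions $\Pi\Lambda$, $\Pi E_i\epsilon$ and $\Pi E_i\Lambda$ are available. The function $\Pi E_i(\epsilon+\Lambda/q)$ is available using only pieces drawn in a disc with their terminals on the boundary.
\end{lem}

\begin{proof}
Let $Z_\star$ be the function of the star with one interior vertex and three edges. It equals $t^{-1}M_x(p)$ for $p=Q(e)s(s-1)$. On the support of $\Pi$, the polynomials $p$ and $p_x$ are distinct and have no common root. So Lemma \ref{kernel} gives
\begin{equation}\label{star}
-q^2\,\Pi Z_\star=\Pi\,(\epsilon+\Lambda/q-t/q)\equiv\Pi\,(\epsilon+\Lambda/q).
\end{equation}
We have $\Pi\epsilon\Lambda=0$ and $\Pi\Lambda^2=t\,\Pi\Lambda\equiv0$. The cube of \eqref{star} is therefore congruent to $\Pi\epsilon$. So $\Pi\epsilon$ and $\Pi\Lambda$ are available.

Next suppose that $d_{23}=0$ and $d_{12}d_{13}\ne0$. If $x_2\ne x_3$, Lemma \ref{kernel} applied to the null pair gives $q^2Z_\star=q-1+E_1+t/q$. If $x_2=x_3$, the formula for $M$ gives $q^2Z_\star=q+t$. Multiplying $Z_\star$ by $[d_{23}=0][d_{12}d_{13}\ne0]$ thus shows that
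\[
S=[d_{23}=0]\,[d_{12}=d_{13}\ne0]+(1-1/q)\,t\,[x_2=x_3]\,[d_{12}\ne0]
\]
is available.

Take the cascade of $S$ with itself and multiply by $\Pi$. Any term involving the second summand of $S$ forces $d_{23}=0$, and so vanishes. What remains is $\Pi E_1t^{-1}M_x(p)$ with $p=Q(e)(s-1)^2$. Again $p$ and $p_x$ are distinct and have no common root, so this equals $\Pi E_1Z_\star$.

By \eqref{star}, the function $\Pi E_1(\epsilon+\Lambda/q)$ is available. We obtained it from stars, edges between terminals and one cascade, so all the pieces can be drawn in a disc. Multiplying by $\Pi\epsilon^2$ gives $\Pi E_1\epsilon$, and subtracting gives $\Pi E_1\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}(1)]
Glue the discs for $\Pi E_1(\epsilon+\Lambda/q)$ and $\Pi E_2(\epsilon+\Lambda/q)$ into a sphere. This expresses $F=\Pi E_1E_2\epsilon^2$, modulo $t\cN$, through planar graphs of branch width at most $3$. On the support of $F$ we have $p_x=Q(e)(s^2-s+1)$. So $\epsilon$ takes the value $\epsilon_q=1$, $-1$ or $0$ according as $q\equiv1$, $2$ or $0\pmod 3$.

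There are $(1-1/q)(t^2-t)$ vectors $e$ with $Q(e)\ne0$. The formula for $M$ then gives
\[
\langle F\rangle_0=-(q-1)q^{-2}\epsilon_q .
\]
This is not a rational function of $q$. Hence one of the graphs has a minor $G$ for which $Y_G$ is not a polynomial. This $G$ is planar, and it has no $C$ or $O$ minor by \cite{BT}.
\end{proof}

\subsection{Arithmetic on a line}

From now on $q$ is odd, and $\chi$ is the quadratic character of $\FF_q$. Each statement below is meant for $q$ coprime to a suitable integer. On the support of $\Pi\Lambda$ write $x_3-x_1=s(x_2-x_1)$, where $s\ne0,1$. Call a function $\varphi(s)$ \emph{available} if $\varphi\,\Pi\Lambda$ is. Counting the vectors $e$ as above gives
\begin{equation}\label{linesum}
\langle\varphi\,\Pi\Lambda\rangle_0=-(1-1/q)\sum_{s\ne0,1}\varphi(s).
\end{equation}

\begin{lem}\label{line}
Available functions of $s$ are closed under pointwise products. They include $[s=a]$ for every $a\in\QQ\setminus\{0,1\}$. For every $a\in\QQ^\times$ they include $\chi(1-s/a)\,[s\ne4a]$.
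\end{lem}

\begin{proof}
Permuting the terminals replaces $s$ by $1-s$ or $1/s$. The cascade of $\varphi\,\Pi\Lambda$ and $\varphi'\,\Pi\Lambda$, multiplied by $\Pi$, gives the multiplicative convolution $\sum_{s'}\varphi(s')\varphi'(s/s')$, where both functions are taken to vanish at $1$. The cascade of $\varphi\,\Pi\Lambda$ with the single edge $yx_3$ takes the value $\varphi(s)$ on the support of $\Pi\Lambda$. Multiplying it by $\varphi'\,\Pi\Lambda$ gives the pointwise product.

On the support of $\Pi\Lambda$, the condition $E_1$ says that $s^2=1$. So $[s=-1]$ is available by Lemma \ref{isosceles}. Every rational number other than $0$ and $1$ is reached from $-1$ by the maps $a\mapsto1-a$ and $a\mapsto1/a$ and by products, without passing through $0$ or $1$. This gives the functions $[s=a]$.

Finally take the cascade of $\Pi E_3\epsilon$ with itself. The first factor requires $Q(y-x_1)=Q(y-x_2)$, and the second requires $Q(x_3-y)=Q(x_3-x_1)$. For $x_1=0$, $x_2=e$ and $x_3=se$, these say that
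\[
p_y(u)=Q(e)(u^2-u+s).
\]
This polynomial does not vanish at $0$, $1$ or $s$, so both factors $\Pi$ equal $1$. Both factors $\epsilon$ equal $\chi(1-4s)$. By the formula for $M$, the value of the cascade is
\[
\chi(1-4s)^2\big(tq^{-2}+q^{-1}\chi(1-4s)\big).
\]
Multiplying by $q\,\Pi\Lambda$ shows that $\chi(1-4s)$ is available. This is the case $a=1/4$. Convolution with $[s=4a]$ gives the other cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}(2)]
Let $\mathcal{R}$ be the $\QQ(q)$-span of the functions $Y_G$ with $G$ of branch width at most $3$. We identify two functions if they agree for all $q$ coprime to some integer. The class of graphs is minor closed, so $\mathcal{R}$ contains the functions $N_G$. It is a ring, because $Y_G$ is multiplicative under gluing at a vertex. By \eqref{linesum} it contains $\sum_{s\ne0,1}\varphi(s)$ for every available $\varphi$.

Taking $\varphi=\chi(1-4s)[s=a]$ shows that $\chi(n)\in\mathcal{R}$ for every $n\in\QQ^\times$. The excluded values $n=1$ and $n=-3$ may be replaced by $4$ and $-12$.

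After translating $x$ we may assume that all $a_i$ are nonzero. By Lemma \ref{line}, $\mathcal{R}$ contains the sum of $\chi\big(\prod_i(1-s/a_i)\big)$ over all $s$ other than $0$, $1$ and the $4a_i$. Each omitted term is $\chi$ of a rational number, so the complete sum lies in $\mathcal{R}$ too. Therefore
\[
|X(\FF_q)|=q+\chi\Big(c\prod_i(-a_i)\Big)\sum_{s\in\FF_q}\chi\Big(\prod_i(1-s/a_i)\Big)
\]
lies in $\mathcal{R}$.
\end{proof}

\end{document}
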